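# Hyperbolicity in the Space of Sine Maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the complex sine family $z\mapsto\lambda\sin z$. We prove that every map of this family that is not infinitely renormalizable is a limit of hyperbolic maps; the critical orbit may be recurrent and unbounded. This is an analog of a theorem of Yoccoz on quadratic polynomials. It follows that hyperbolicity is dense among sine maps if and only if it is dense among quadratic polynomials. We also describe the behavior of almost every orbit when all cycles are repelling, and show that the bifurcation locus is connected. The main step is a statement about orbits that resembles the Squeezing Lemma of Rempe and Schleicher.

## 1. Introduction

Eremenko and Lyubich [EL] conjectured that hyperbolic maps are dense in natural families of entire functions with finitely many singular values. We consider this question for the sine family
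$$f_\lambda(z)=\lambda\sin z,\qquad\lambda\in\mathbb C^*.$$
These maps are odd, have no finite asymptotic values, and have two critical values $\pm\lambda$. Up to symmetry there is thus one critical orbit, and $f_\lambda$ is *hyperbolic* exactly when it has an attracting cycle.

The sine family contains copies of the Mandelbrot set $\mathcal M$, so the question is at least as hard as for quadratic polynomials. It might well be harder. The critical orbit can make arbitrarily long excursions towards $\infty$ and return each time, a behavior that polynomials do not have. We show that it causes no additional obstruction.

A *renormalization* of $f_\lambda$ is a quadratic-like restriction of $f_\lambda^r$ or $-f_\lambda^r$, for some $r\ge1$, whose filled Julia set is connected and contains $\lambda$. It is hybrid equivalent to a quadratic polynomial [DH], and its existence forces the critical orbit to be bounded. We call $f_\lambda$ *infinitely renormalizable* if it has a renormalization for which this polynomial is infinitely renormalizable.

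**Theorem 1.1 (Approximation by Hyperbolic Maps).** *If $f_\lambda$ is not infinitely renormalizable, then $\lambda$ is a limit of hyperbolic parameters. In particular, this holds whenever the critical orbit is unbounded.*

We do not settle the infinitely renormalizable case. What remains of it is exactly the classical conjecture for $\mathcal M$.

**Theorem 1.2 (Sine Maps and Quadratic Polynomials).** *Hyperbolic maps are dense in the sine family if and only if they are dense in the family $z\mapsto z^2+c$.*

Both theorems follow from a description of typical orbits.

**Theorem 1.3 (Typical Orbits).** *Suppose that all cycles of $f_\lambda$ are repelling. Then either almost every point escapes to $\infty$, or $f_\lambda$ has a renormalization, with Julia set $K$, such that almost every nonescaping point is eventually mapped into $K\cup(-K)$.*

The main difficulty is to control orbits near $\infty$. Our strategy resembles that of the Squeezing Lemma of Rempe and Schleicher [RS], which concerns curves to $\infty$ in the parameter plane of $e^z+\kappa$. They place such a curve among separating curves of known combinatorics. If its address grows moderately, it is squeezed onto escaping parameters; if the address grows too fast, the separating curves cut it off.

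We prove a similar alternative for orbits. We construct a periodic array of separating curves, called *fences*, in the dynamical plane. An unbounded orbit that stays between two fences is forced to escape. An orbit that passes infinitely many fences admits pullbacks of bounded degree, and almost no nonescaping orbit does so.

**Theorem 1.4 (Squeezing Lemma for Orbits).** *Suppose that all cycles of $f_\lambda$ are repelling. Then almost every point with unbounded orbit escapes. If the critical orbit is unbounded, then almost every point escapes.*

Combined with a squeezing argument in the parameter plane, our results also give an analog of the main theorem of [RS].

**Corollary 1.5 (Connectivity of the Bifurcation Locus).** *Every stable component of the sine family is bounded, and the bifurcation locus is connected.*

### Historical remarks

McMullen [McM1] showed that the escaping set of a sine map has positive area. It is known to have full area when the critical orbits are preperiodic [S] or escape quickly [He]. Rempe and van Strien excluded invariant line fields for nonrecurrent maps with bounded postsingular set [RvS1], and proved density of hyperbolicity in real families, including real cosine maps [RvS2]. Qiu and Wang [QW1, QW2] constructed puzzles for cosine maps with bounded or escaping critical orbits, and used them to study Fatou components and hyperbolic components. None of these results covers a critical orbit that is unbounded and does not escape.

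Our fences consist of periodic dynamic rays [RoS]. For bounded critical orbits, their existence follows from the landing theorem of Benini and Rempe [BR]. We need them without this assumption and therefore give a proof. It uses an area count on a torus, as in the Pommerenke–Levin–Yoccoz inequality [Hu], and Przytycki's device of shrinking neighborhoods [P]. Our treatment of bounded orbits adapts the methods of Branner and Hubbard [BH], Yoccoz [Hu] and Lyubich [L].

### Structure of the article

In Section 2 we deduce Theorems 1.1 and 1.2 from Theorem 1.3. Section 3 constructs the fences. In Section 4 we prove a precise version of the Squeezing Lemma, and Section 5 completes the proof of Theorem 1.3. Corollary 1.5 is proved in Section 6.

### Some remarks on notation

We write $f=f_\lambda$, $z_n=f^n(z)$ and $v_n=f^n(\lambda)$. The points $\pm v_n$, $n\ge0$, are called *postcritical*. The critical points are $c_k=\pi/2+k\pi$, the escaping set is $I$, and $F(t)=e^t-1$. The disk of radius $r$ around $z$ is $\mathbb D_r(z)$. Unless stated otherwise, $C$ and $c$ denote positive constants depending only on $\lambda$. We have
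$$|\lambda|\sinh|\operatorname{Im}z|\le|f(z)|\le|\lambda|\cosh(\operatorname{Im}z).\tag{1.1}$$

If a simply connected domain contains at most one critical value, then each component of its preimage is simply connected. The component is mapped properly, with degree two if the domain contains a critical value and conformally otherwise.

Proofs end with $\blacksquare$, and quoted results with $\square$.

## 2. Stable Parameters

**Proposition 2.1 (Known Facts).**

1. *If all cycles of $f$ are repelling, then $J(f)=\mathbb C$, and both periodic and escaping points are dense* [EL].
2. *The set $I$ supports no invariant line field* [R].
3. *The set $\mathbb C\setminus I$ has finite area in every vertical strip of width $2\pi$* [ZY].
4. *If all finite cycles of a quadratic polynomial are repelling and it is not infinitely renormalizable, then its Julia set has zero area* [L, Sh].
5. *If the Julia set of $z^2+c$ supports an invariant line field, then $c$ lies in a nonhyperbolic component of the interior of $\mathcal M$* [MSS, McM2]. $\square$

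Quasiconformal maps preserve sets of zero area. So Theorem 1.3, together with (2) and (4), gives the following.

**Corollary 2.2 (No Invariant Line Fields).** *If all cycles of $f$ are repelling and $f$ is not infinitely renormalizable, then almost every point escapes, and $f$ has no invariant line field.* $\blacksquare$

The next lemma is standard; compare [EL, MSS].

**Lemma 2.3 (Line Fields at Stable Parameters).** *Suppose that $\lambda_0$ is not a limit of hyperbolic parameters. Then all cycles of $f_{\lambda_0}$ are repelling, and $f_{\lambda_0}$ has an invariant line field that is also invariant under $z\mapsto-z$.*

*Proof.* Along a cycle $(z_j)$ we have $f'(z_j)^2=\lambda^2-z_{j+1}^2$. Fix the period and let $\lambda$ range over a compact subset of $\mathbb C^*$. If one point of the cycle is sufficiently large, then all its points are large. In that case the multiplier is large, and differentiating $z_{j+1}=\lambda\sin z_j$ with respect to $\lambda$ gives $|\dot z_j|\le\frac12|\dot z_{j+1}|+2/|\lambda|$. Thus large cycles move with bounded speed.

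Suppose that the multiplier is a constant of modulus one on a component of the curve $\{(\lambda,z):f_\lambda^p(z)=z\}$. By the above, this component projects properly to $\mathbb C^*$, hence onto. But for $|\lambda|<1$ both critical values are attracted to $0$, and there is no indifferent cycle. So every indifferent cycle can be perturbed to an attracting one.

Let $\Delta$ be a disk around $\lambda_0$ without hyperbolic parameters. Then all cycles are repelling throughout $\Delta$. They cannot run off to $\infty$, so they move holomorphically over $\Delta$. By Proposition 2.1(1) and the $\lambda$-lemma, this motion extends to odd quasiconformal homeomorphisms $h_\lambda$ of $\mathbb C$ conjugating $f_{\lambda_0}$ to $f_\lambda$. Since $h_\lambda(0)=0$ and $f_\lambda'(0)=\lambda$, the map $h_\lambda$ is not conformal for $\lambda\ne\lambda_0$. Its dilatation gives the line field. $\blacksquare$

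*Proof of Theorems 1.1 and 1.2, using Theorem 1.3.* Theorem 1.1 follows from Lemma 2.3 and Corollary 2.2.

Suppose that some $\lambda_0$ is not a limit of hyperbolic parameters. The line field of Lemma 2.3 vanishes almost everywhere on $I$. By Theorem 1.3 and symmetry, there is a renormalization whose Julia set meets the support of the line field in positive area. The line field is invariant under $\pm f^r$, so straightening transports it to the Julia set of a quadratic polynomial. By Proposition 2.1(5), hyperbolicity is not dense among quadratic polynomials.

Conversely, let $p=c_{2k}$ with $k$ large, and put $\lambda=p-2b/p$ with $|b|<3$. In the coordinate $u=-\lambda(z-p)/2$, the map $f_\lambda$ takes the form
$$u\mapsto u^2+b+O(p^{-2}),\qquad|u|\le10.$$
This is a Mandelbrot-like family in the sense of [DH], so straightening maps its connectedness locus homeomorphically onto $\mathcal M$. A nonhyperbolic component of the interior of $\mathcal M$ then corresponds, by invariance of domain, to an open set of parameters $\lambda$. For these, the critical orbit stays in a small Julia set containing no attracting cycle, so $f_\lambda$ is not hyperbolic. $\blacksquare$

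## 3. Fences

In this section we assume only that $|\lambda|>1$ and $\lambda\notin I$.

**Definition 3.1 (Fence).** A *fence* is a set $\Gamma$ consisting of $0$ and a finite nonempty family of disjoint injective curves $\gamma:(0,\infty)\to\mathbb C^*$ with the following properties.

1. $\gamma(t)\to0$ as $t\to0$, and $\operatorname{Re}\gamma$ is bounded.
2. For large $t$, the function $|\operatorname{Im}\gamma(t)|$ is strictly increasing and equal to $t+O(1)$.
3. The family is invariant under $\gamma\mapsto-\gamma$.
4. There is a permutation $\gamma\mapsto\tilde\gamma$ of the family with $f(\gamma(t))=\tilde\gamma(F(t))$.

All points of $\Gamma\setminus\{0\}$ escape, so $\Gamma$ contains no critical points or critical values.

**Theorem 3.2 (Existence of Fences).** *The map $f$ has a fence.*

The idea is to pull back a large piece of the upper half plane towards $0$ repeatedly, and to show by an area count that the pullbacks become periodic. The critical orbit could obstruct them. We therefore first choose a height at which it cannot.

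**Lemma 3.3 (Choice of Height).** *There are arbitrarily large $Y$ for which some $n\in\mathbb N\cup\{\infty\}$ satisfies*
$$|\operatorname{Im}v_j|\le Y\ \text{ for all } j\le n,\qquad\text{and}\qquad|\operatorname{Re}v_n|\ge Y^6\ \text{ if } n<\infty.$$

*Proof.* If the critical orbit is bounded, take $n=\infty$. Otherwise, call $n$ a record if $|v_n|>|v_j|$ for all $j<n$. There are infinitely many records. Since $\lambda\notin I$, infinitely many of them satisfy $|v_{n+1}|\le|v_n|$. For such an $n$, define $Y$ by $\sinh Y=|v_n|$. By (1.1), $|\operatorname{Im}v_j|\le Y$ for $j\le n$. Hence $|\operatorname{Re}v_n|\ge\sinh Y-Y$. $\blacksquare$

Fix such $Y$ and $n$, with $Y$ sufficiently large in terms of $\lambda$.

### Lifting to the linearizing plane

Let $H=\{\operatorname{Im}w>Y\}$ and $b=ie^{3Y}$. Choose a Möbius map $M:H\to\mathbb D$ with $M(b)=0$, and set
$$H(\delta)=\{w\in H:|M(w)|<1-\delta\},\qquad H_k=H(e^{-kY}).$$
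Direct computation gives
$$B:=\{\operatorname{Im}w\ge2Y,\ |w|\le e^{4Y}\}\subset H_5,\qquad H_6\subset\{|w|\le e^{10Y}\}.$$

Suppose that $\psi$ is univalent on $H(\delta)$ and that its image contains no disk of radius greater than $\pi$. By Koebe's theorem, $|(\psi\circ M^{-1})'(u)|\le4\pi/(1-\delta-|u|)$. Integrating, we obtain
$$\operatorname{diam}\psi\bigl(H(\delta+e^{-9Y})\bigr)\le72\pi Y.\tag{3.1}$$
This applies to every branch of $f^{-i}$ with $i\ge1$, because $f$ is $2\pi$-periodic and injective on its image. It also applies to the logarithm of any nonvanishing univalent function.

Let $\varphi$ be the odd entire function with $\varphi'(0)=1$ and $\varphi(\lambda\zeta)=f(\varphi(\zeta))$. Define
$$h(\zeta)=\max\Bigl(\log|\zeta|,\ \sup_{i\ge1}|\operatorname{Re}\varphi(\lambda^{-i}\zeta)|\Bigr).$$
Note that $h(\pm\zeta/\lambda)\le h(\zeta)$.

**Lemma 3.4 (Unobstructed Lifts).** *Suppose that $\varphi(\zeta)\in B$ and $h(\zeta)\le Y^5$. Then there is a branch $\Psi:H_7\to\mathbb C^*$ of $\varphi^{-1}$ with $\Psi(\varphi(\zeta))=\zeta$. For $w\in H_6$,*
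$$h(\Psi(w))\le h(\zeta)+CY\qquad\text{and}\qquad\log|\Psi(w)|\le\log|\zeta|+CY.$$

*Proof.* Put $u_i=\varphi(\lambda^{-i}\zeta)$, $N=\lfloor Y^6\rfloor$ and $\Omega_i=H(ie^{-9Y})$. Then $\Omega_N\supset H_8$. We claim that, for $i\le N$, there is a branch $\psi_i$ of $f^{-i}$ on $\Omega_i$ with $\psi_i(u_0)=u_i$.

Given $\psi_i$, it suffices to show that $\psi_i(\Omega_{i+1})$ omits the critical values. Suppose that $\psi_i(w)=\pm\lambda$ for some $w\in\Omega_{i+1}$. Then $w=\pm v_i$ lies in $H$, so $i>n$. The map $f^n\circ\psi_i$ is a branch of $f^{-(i-n)}$ on $\Omega_i$. It sends $u_0$ to $u_{i-n}$ and $w$ to $\pm v_n$. By (3.1),
$$|\operatorname{Re}v_n|\le h(\zeta)+72\pi Y<Y^6.$$
This contradicts Lemma 3.3 and proves the claim.

We have $|u_N|\le2e^{Y^5}|\lambda|^{-N}$. The map $\psi_N$ omits $0$, so (3.1) applied to $\log\psi_N$ gives $|\psi_N|\le e^{CY}|u_N|$ on $H_7$. Thus $\psi_N(H_7)$ lies in the domain of the local inverse $\varphi_0^{-1}$ of $\varphi$ at $0$. Set $\Psi=\lambda^N\cdot\varphi_0^{-1}\circ\psi_N$.

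The estimates follow by applying (3.1) to $\log\Psi$ and to the branches $\varphi(\lambda^{-i}\Psi)$ of $f^{-i}$. $\blacksquare$

### A periodic sequence of lifts

Choose $\zeta_0$ of smallest modulus with $\operatorname{Im}\varphi(\zeta_0)=2Y$. Since $\varphi$ is odd, it maps $\mathbb D_{|\zeta_0|}(0)$ into the strip $\{|\operatorname{Im}w|<2Y\}$. The Schwarz lemma gives $|\zeta_0|\le CY$, and $|\varphi(\zeta)|\le CY$ for $|\zeta|\le|\zeta_0/\lambda|$. So $h(\zeta_0)\le CY$, and $\varphi(\zeta_0)\in B$ by (1.1).

Given $\zeta_j$ as in Lemma 3.4, let $\Psi_j$ be the corresponding branch and put $\xi_j=\Psi_j(b)$. The point $\varphi(\xi_j/\lambda)$ is a preimage of $b$ under $f$. Its imaginary part is $\pm3Y+O(1)$, and its real part has modulus at most $h(\xi_j)$. So there is a unique sign $\varepsilon_j$ such that
$$\zeta_{j+1}:=\varepsilon_j\xi_j/\lambda\quad\text{satisfies}\quad\varphi(\zeta_{j+1})\in B.$$
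By induction, $h(\zeta_j)\le C(j+1)Y$. Hence the construction can be continued for all $j\le J:=\lfloor Y^{7/2}\rfloor$, and $h\le Y^5$ on all the sets $\Psi_j(H_6)$.

**Lemma 3.5 (Repetition).** *The points $\xi_0,\dots,\xi_J$ are not all distinct.*

*Proof.* Suppose that they are. Then the $\Psi_j$ are distinct branches of $\varphi^{-1}$, so the sets $\Psi_j(H_6)$ are pairwise disjoint.

Let $\zeta\in\Psi_j(H_6)$ and $u_i=\varphi(\lambda^{-i}\zeta)$. We have $|u_0|\le e^{10Y}$, and $|\operatorname{Re}u_i|\le Y^5$ for $i\ge1$. By (1.1) and induction, $|u_i|\le2Y^5$ for $i\ge1$, and $|\operatorname{Im}u_i|\le C\log Y$ for $i\ge2$. In particular, $u_i\notin H$ for $i\ge2$. It follows that $\bigcup_j\Psi_j(H_6)$ projects injectively to the torus $\mathbb C^*/\lambda^{2\mathbb Z}$. In the metric $|d\zeta/\zeta|$, this torus has area $4\pi\log|\lambda|$.

Call $j$ *long* if $|\xi_j|>|\lambda|^{1/2}|\zeta_j|$. The hyperbolic geodesic of $H$ from $\varphi(\zeta_j)$ to $b$ lies in $H_5$ and has length at most $6Y$. If $j$ is long, then at some point of this geodesic the hyperbolic derivative of $\log\Psi_j$ is at least $c/Y$. By Koebe's theorem, $\Psi_j(H_6)$ has area at least $c/Y^2$ in the torus. So at most $CY^2$ indices are long.

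In passing from $\zeta_j$ to $\zeta_{j+1}$, the quantity $\log|\zeta_j|$ increases by at most $CY$ if $j$ is long. Otherwise it decreases by at least $\frac12\log|\lambda|$. Therefore
$$\log|\zeta_J|\le CY^3-cY^{7/2}.$$
For large $Y$, this contradicts $|\varphi(\zeta_J)|\ge2Y$. $\blacksquare$

*Proof of Theorem 3.2.* The point $\xi_j$ determines $\Psi_j$, $\varepsilon_j$ and $\xi_{j+1}$. After discarding an initial segment, we may thus regard all these sequences as periodic and indexed by $j\in\mathbb Z$.

Let $L_j$ be the holomorphic map on $H$ with $f\circ L_j=\varepsilon_j\,\mathrm{id}$ and $L_j(b)=\varphi(\zeta_{j+1})$. From the formula for the sine,
$$L_j(w)=i\log w+a_j+O(|w|^{-2}),\qquad L_j'(w)=\frac iw\bigl(1+O(|w|^{-2})\bigr),$$
where $\operatorname{Im}a_j=\log(2/|\lambda|)$ and $|\operatorname{Re}a_j|\le Y^5+C$. Put $T=3Y$ and
$$S_t=\{|\operatorname{Re}w|\le2Y^5,\ |\operatorname{Im}w-t|\le|\operatorname{Im}a_j|+1\}.$$
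For $t\ge T$, the map $L_j$ sends $S_{F(t)}$ into $S_t$. On $S_{F(t)}$ it satisfies $|L_j'|\le2/F(t)$ and $|\arg L_j'|\le CY^5/F(t)$. Hence the limit
$$g_j(t)=\lim_{N\to\infty}L_{j-1}\circ\dots\circ L_{j-N}\bigl(iF^N(t)\bigr)\in S_t$$
exists uniformly for $t\ge T$, and $g_{j+1}(t)=L_j(g_j(F(t)))$. The tangents of the approximating curves are within angle $\pi/4$ of the upward vertical. So the same is true of all nondegenerate chords of $g_j$.

We now extend these curves to $0$. The maps $\Psi_{j+1}\circ L_j$ and $\varepsilon_j\lambda^{-1}\Psi_j$ are both lifts of $L_j$ under $\varphi$, and both send $b$ to $\zeta_{j+1}$. So they agree on the rectangle $S_{F(T)}$, which contains $b$. Define $\hat g_j=\Psi_j\circ g_j$ on $[T,F(T)]$; this is possible because $g_j([T,F(T)])\subset B$. The relation
$$\hat g_{j+1}(t)=\varepsilon_j\lambda^{-1}\hat g_j(F(t))$$
then holds at $t=T$, and we use it to extend $\hat g_j$ continuously to $(0,F(T)]$. Clearly $\hat g_j(t)\to0$ as $t\to0$. Setting $g_j=\varphi\circ\hat g_j$ on this interval, we have
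$$f(g_{j+1}(t))=\varepsilon_jg_j(F(t))\qquad\text{for all }t>0.$$

It remains to check that the curves $\pm g_j$ are injective, and pairwise equal or disjoint. Since $|\operatorname{Im}f^N(\pm g_j(t))|=F^N(t)+O(1)$ as $N\to\infty$, a point on these curves determines its parameter $t$. This gives injectivity, and hence also strict monotonicity of $\operatorname{Im}g_j$ on $[T,\infty)$.

If two of the curves meet at some $t\ge T$, then their signs and their sequences of branches $L_{j-1},L_{j-2},\dots$ agree. So they coincide on $[T,\infty)$. If they meet at an arbitrary $t$, apply this to their images under $f^N$, where $F^N(t)>T$. The curves consist of escaping points, so $f^N$ is locally injective along them, and they coincide near $t$. The set of parameters at which they meet is therefore open and closed. $\blacksquare$

## 4. Squeezing Between Fences

In this section and the next, all cycles of $f$ are repelling. In particular, $|\lambda|>1$.

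### Regular points

**Lemma 4.1 (Density of Escaping Points).** *For every $d>0$, the density of $I$ in disks of radius at least $d$ is bounded away from zero.*

*Proof.* It suffices to consider disks of radius exactly $d$. For disks far from the real axis, use Proposition 2.1(3). The remaining disks form a compact family modulo translation by $2\pi$. Each of them meets $I$ in positive area, because $J(f)=\mathbb C$ and $I$ has positive area. $\blacksquare$

Call $z$ *regular* if there are $a>0$ and $N\ge1$ such that, for infinitely many $n$, some radius $d_n\le1$ has the following properties:

- $I$ has density at least $a$ in $\mathbb D_{d_n/2}(z_n)$;
- $f^n$ maps a simply connected neighborhood of $z$ properly onto $\mathbb D_{d_n}(z_n)$, with degree at most $N$.

**Lemma 4.2 (Regular Points Escape).** *Almost every regular point escapes.*

*Proof.* Let $\chi_n$ be a Riemann map from $\mathbb D$ onto the neighborhood in the definition, with $\chi_n(0)=z$. Then $\beta_n=(f^n\circ\chi_n-z_n)/d_n$ is a Blaschke product of degree at most $N$ that fixes $0$.

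Limits of such products are again nonconstant Blaschke products. So there is $r=r(N)<1$ with $\beta_n(\mathbb D_r(0))\supset\mathbb D_{1/2}(0)$. Since $|\beta_n'|\le1/(1-r^2)$ on $\mathbb D_r(0)$, the area of $\chi_n^{-1}(I)\cap\mathbb D_r(0)$ is bounded below. By Koebe's theorem, $I$ has density bounded below in a disk around $z$ of radius comparable to $|\chi_n'(0)|$.

These radii tend to zero. Indeed, every fixed disk around $z$ contains a periodic point and an escaping point, so the diameters of its images tend to $\infty$. Thus $z$ is not a density point of $\mathbb C\setminus I$. $\blacksquare$

**Lemma 4.3 (Discrete Critical Orbits).** *If the critical orbit escapes or is finite, then almost every point escapes.*

*Proof.* Let $z\notin I$, and let $x$ be a finite accumulation point of its orbit. Choose $d\le1$ such that $D=\mathbb D_{2d}(x)$ contains no postcritical point, except possibly $x$.

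Pull $D$ back along $z,\dots,z_n$, where $z_n\in\mathbb D_d(x)$. By induction, each pullback is simply connected and contains exactly one corresponding preimage of $x$, which is the only postcritical point it can contain. If two pullbacks contained a critical value, then $v_j=\pm\lambda$ for some $j\ge1$, giving a superattracting cycle. So the total degree is at most two, and $z$ is regular by Lemma 4.1. $\blacksquare$

From now on we assume that the critical orbit is infinite and does not escape. Fix a fence $\Gamma$. It contains no postcritical point.

**Lemma 4.4 (Density Near the Fence).** *There is $a>0$ such that $I$ has density at least $a$ in $\mathbb D_{d/2}(w)$ whenever $w\notin\Gamma$ and $d=\min(1,\operatorname{dist}(w,\Gamma))$.*

*Proof.* Fix a small $\epsilon>0$. By Lemma 4.1 we may assume that $d<\epsilon$. Choose $x\in\Gamma$ with $|w-x|=d$, and put $\Lambda_j=|(f^j)'(x)|$.

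There is $\theta>1$ such that $|f'|\ge\theta$ on $\Gamma$ outside a compact subset of $\Gamma\setminus\{0\}$. Each orbit in $\Gamma$ visits this subset a bounded number of times, and $f'$ does not vanish there. Hence $\Lambda_l\ge c\,\theta^{l-j}\Lambda_j$ for $l\ge j$, with $c>0$ independent of $x$.

Let $k$ be minimal with $d\Lambda_k\ge\epsilon$. Then $\sum_{j<k}d\Lambda_j=O(\epsilon)$. The function $f''/f'=-\tan$ is bounded on a uniform neighborhood of $\Gamma$. If $\epsilon$ is small enough, induction on $j\le k$ therefore gives
$$\left|\log\frac{(f^j)'(y)}{(f^j)'(x)}\right|\le\frac1{10}\qquad\text{for }y\in\mathbb D_{2d}(x).$$
So $f^k$ is univalent on $\mathbb D_{d/2}(w)$ with bounded distortion, and the image contains a disk of radius $d\Lambda_k/4\ge\epsilon/4$. Apply Lemma 4.1 to this disk. $\blacksquare$

### The puzzle

A *piece of depth $n$* is a component of $\mathbb C\setminus f^{-n}(\Gamma)$. Pieces of depth $0$ are called *sectors*. Any two pieces are nested or disjoint, and we regard pieces of different depths as different.

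For a curve $\gamma$ of the fence, $\ell=\gamma\cup\{0\}\cup(-\gamma)$ divides the plane into two sides, which are exchanged by $z\mapsto-z$. So no piece contains both critical values. It follows that every piece is simply connected, and that $f$ maps a piece of depth $n+1$ onto one of depth $n$ with degree one or two. The *degree* of a piece of depth $n$ is the degree of $f^n$ on it.

The maps $z\mapsto\pm z+k\pi$ permute the pieces of each positive depth and preserve their degrees. Moreover, all translates $\ell+k\pi$ lie in $f^{-1}(\Gamma)$. Hence every piece of positive depth has bounded real part.

Call $z$ *free* if its orbit avoids $\Gamma$. Apart from the countably many preimages of $0$, every nonescaping point is free. For free $z$, let $P_n(z)$ be the piece of depth $n$ containing $z$. Its degree is $2^k$, where $k$ is the number of $j\in\{1,\dots,n\}$ for which $P_{n-j}(z_j)$ contains a critical value.

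We call $z$ *persistent* if it is free and the degree of $P_n(z)$ tends to $\infty$. This property is invariant under taking images and preimages.

**Lemma 4.5 (First Entry).** *A persistent orbit meets only finitely many pieces of any given degree.*

*Proof.* Let $P$ be a piece of depth $m$ and degree $d$, and let $n$ be the first time that $z_n\in P\cup(-P)$. Consider the pieces $P^j=P_{m+n-j}(z_j)$ for $0\le j\le n$.

Suppose that $P^j$ and $P^{j'}$, with $j<j'$, both contain a critical value. Then $P^j\subset\pm P^{j'}$, and so $z_{j+n-j'}\in\pm P$. This contradicts the choice of $n$. Hence $P_{m+n}(z)$ has degree at most $2d$.

If $z$ is persistent, this bounds $m+n$ in terms of $z$ and $d$. The pair $(m,n)$ determines $P$ up to sign. $\blacksquare$

We can now give the precise form of the Squeezing Lemma. Together with Lemma 4.3, it implies Theorem 1.4.

**Theorem 4.6 (Squeezing Lemma).**

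*(a) Almost every point that is not persistent escapes.*

*(b) If $z$ is persistent, then its orbit has bounded real parts, and it is either bounded or escaping.*

*(c) If $z$ is persistent, then its orbit enters $P_m(\lambda)\cup P_m(-\lambda)$ for every $m$. Moreover, $\lambda$ is persistent and its orbit is bounded.*

*Proof.* (a) Let $z$ be free and not persistent. Put $d_n=\min(1,\operatorname{dist}(z_n,\Gamma))$. The disk $\mathbb D_{d_n}(z_n)$ lies in a sector, so its pullback to $z$ lies in $P_n(z)$. By Lemma 4.4, $z$ is regular. Now apply Lemma 4.2.

(b) Pieces of depth one have degree at most two, so the orbit meets only finitely many of them. Hence $|\operatorname{Re}z_n|\le A$ for some $A$ and all $n$. By (1.1),
$$|\operatorname{Im}z_{n+1}|\ge\sinh|\operatorname{Im}z_n|-A.\tag{4.1}$$
So the orbit escapes once its imaginary part exceeds a bound depending only on $A$.

(c) If the orbit avoided $P_m(\pm\lambda)$, then every $P_n(z)$ would have degree at most $2^m$. So it enters these pieces for every $m$, and by Lemma 4.5 their degrees tend to $\infty$. Thus $\lambda$ is persistent. Since $\lambda\notin I$, its orbit is bounded by (b). $\blacksquare$

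## 5. Persistent Orbits

To prove Theorem 1.3, it remains to consider persistent nonescaping points. We may assume that $\lambda$ is persistent, and so has bounded orbit.

### Truncating the puzzle

Given $A>0$, choose an open square $Q$ centered at $0$, with sides parallel to the axes, so large that the following hold.

- **(Q1)** $Q$ contains all postcritical points, and all nonescaping orbits that stay in $\{|\operatorname{Re}z|\le A\}$.
- **(Q2)** If $|\operatorname{Re}z|\le A$ and $f(z)\in\overline Q$, then $z\in Q$.
- **(Q3)** Each curve of $\Gamma$ meets $\partial Q$ exactly once.

This is possible by (4.1), (1.1) and Definition 3.1.

For a piece $P$ of depth $n$, put $P^*=P\cap f^{-n}(Q)$. If $S$ is a sector, then $S^*$ is a Jordan domain. It contains all postcritical points of $S$ and has none on its boundary. Hence, if $f^n(P)=S$, then $P^*$ is a bounded Jordan domain, mapped onto $S^*$ with the degree of $P$. Its closure is a component of $f^{-n}(\overline{S^*})$.

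We call the combinatorics *periodic* if there are $r\ge1$ and a sign $\varepsilon$ such that $\varepsilon v_r\in P_n(\lambda)$ for all $n$.

### Periodic combinatorics

**Proposition 5.1 (Renormalization).** *If the combinatorics is periodic, then $f$ has a renormalization, with Julia set $K$, such that every persistent nonescaping point is eventually mapped into $K\cup(-K)$.*

*Proof.* Take $r$ minimal, and write $G=\varepsilon f^r$ and $P_n=P_n(\lambda)$. Choose $m$ such that $P_m(v_j)$ contains no critical value for $0<j<r$. Then $G:P_{n+r}\to P_n$ has degree two for all $n\ge m$. Moreover, every postcritical point in $P_m$ belongs to $X:=\bigcap_nP_n$.

Let $z$ be persistent, and suppose that its orbit avoids $X\cup(-X)$. By Theorem 4.6(c), there are arbitrarily large $k$ such that $\pm z_n\in P_k\setminus P_{k+1}$ for some $n$. If $k-r\ge m$, then $G$ maps $P_k\setminus P_{k+1}$ into $P_{k-r}\setminus P_{k-r+1}$. Iterating, we find $n'$ and $k'$ with
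$$\pm z_{n'}\in P_{k'}\setminus P_{k'+1},\qquad m\le k'<m+r,\qquad n'+k'=n+k.$$
The piece $P_{k'+1}(z_{n'})$ contains no postcritical point, so its pullback to $z$ is conformal. Thus $P_{n+k+1}(z)$ has degree at most $2^{m+r}$, contradicting persistence.

Now choose $A$ such that $\{|\operatorname{Re}z|\le A\}$ contains all the pieces $P_1(\pm v_j)$, and truncate. By (Q2), the domains $P_n^*$ are nested. So
$$K=\bigcap_n\overline{P_n^*}$$
is a full continuum. By (Q1), it contains all nonescaping points of $X$. It contains $\lambda$ and the critical point of $G$ in $P_{m+r}$. These two points are distinct, since there is no superattracting cycle.

Let $V$ be a Jordan domain containing $\overline{P_m^*}$ and no further critical values of $G$. Let $U$ be the component of $G^{-1}(V)$ containing $K$. Then $G:U\to V$ has degree two, and $G^{-1}(K)\cap U=K$.

Uniformize $\mathbb C\setminus K$ by the exterior of the unit disk. As in [DH], reflection turns $G$ into a real-analytic double covering $E$ of the unit circle, without critical points. A nonrepelling cycle of $E$ on the circle would attract an open set of points outside the disk. This would give an open set of bounded orbits of $f$, contradicting the density of $I$.

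By Mañé's theorem [Ma], a $C^2$ covering of the circle of degree two without critical points, all of whose cycles are repelling, is expanding. Hence the circle has a thin annular neighborhood whose preimage under $E$ is compactly contained in it, and in which only points of the circle remain forever. So $G$ has a quadratic-like restriction with filled Julia set $K$. $\blacksquare$

### Nonperiodic combinatorics

**Lemma 5.2 (A Piece Away from the Fence).** *If the combinatorics is not periodic, then $\overline{P_1(v_s)}\cap\Gamma=\emptyset$ for some $s\ge0$.*

*Proof.* The set $f^{-n}(\Gamma)$ is a locally finite disjoint union of lifts of $\Gamma$, one of which is $\Gamma$ itself. So each sector $S$ contains exactly one piece $S_n$ of depth $n$ whose closure meets $\Gamma$. Near $0$, the map $f$ induces a permutation $S\mapsto S'$ of the sectors, and $f(S_{n+1})=S'_n$.

Suppose that every postcritical point lies in some $S_1$. We show by induction that, for each $n$, every postcritical point lies in some $S_n$. Let $x\in S_1$ be postcritical. By the induction hypothesis, $f(x)\in S'_n$, and any critical value in $S'$ also lies in $S_n'$. So the preimage of $S_n'$ in $S_1$ is connected. It therefore equals $S_{n+1}$, and $x\in S_{n+1}$.

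If $r$ is the period of the sector containing $\lambda$, it follows that $v_r\in P_n(\lambda)$ for all $n$. This is a contradiction. $\blacksquare$

The next result is due to Branner, Hubbard, McMullen and Lyubich [BH, L]. We include the short argument.

**Proposition 5.3 (Zero Area).** *Let $V$ be a bounded Jordan domain, and let $U_0,\dots,U_l\Subset V$ be disjoint Jordan domains. Suppose that $g$ maps $U_0$ onto $V$ properly with degree two, and each other $U_i$ conformally onto $V$. Let $K(g)$ be the set of points that can be iterated forever, and let $W_n(x)$ be the component of $g^{-n}(V)$ containing $x$.*

*Assume that the critical point $\omega$ lies in $K(g)$, and that no $p\ge1$ satisfies $g^p(\omega)\in W_n(\omega)$ for all $n$. Then $K(g)$ has zero area.*

*Proof.* Let $e_n(x)$ be the degree of $g^n:W_n(x)\to V$. We first show that
$$\sum_n\frac1{e_n(x)}=\infty\qquad\text{for all }x\in K(g).\tag{5.1}$$
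If the orbit of $g(x)$ avoids some $W_m(\omega)$, then $e_n(x)$ is bounded. Otherwise, let $n(m)\ge0$ be the time at which $x$ first enters $W_m(\omega)$. The corresponding pullback is conformal, so $e_{n(m)+m}(x)=e_m(\omega)$. The indices $n(m)+m$ are distinct. It therefore suffices to treat $x=\omega$, assuming that $\omega$ returns to every $W_m(\omega)$.

Call $W_n(\omega)$ a *child* of $W=W_m(\omega)$ if $g^{n-m}$ maps it onto $W$ with degree two. Each domain is the child of at most one other. We claim that each $W$ has at least two children.

Let $R$ be the first return map to $W$. The component $W^1\ni\omega$ of its domain is a child. By our assumption, there is a smallest $k\ge1$ with $R^k(\omega)\notin W^1$. This point lies in another component of the domain of $R$, which is mapped conformally onto $W$. Pull this component back along $\omega,R(\omega),\dots,R^k(\omega)$. The intermediate pullbacks omit $\omega$, because $R^j(\omega)\in W^1$ for $j<k$. So we obtain a second child.

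Thus $V$ has at least $2^k$ descendants in generation $k$, each of degree $2^k$. This proves (5.1).

Choose a Jordan domain $V'\Subset V$ containing all the $U_i$, and let $a$ be the modulus of $V\setminus\overline{V'}$. The domain $W_n'=W_n\cap g^{-n}(V')$ contains all components of $g^{-n-1}(V)$ that lie in $W_n$. It is surrounded in $W_n$ by an annulus of modulus $a/e_n$. By the modulus–area inequality [Mi, Appendix B],
$$\operatorname{area}W_n\ge(1+4\pi a/e_n)\operatorname{area}W_n'.$$
By induction on $n$,
$$\int_{K(g)}\prod_{k<n}\Bigl(1+\frac{4\pi a}{e_k(x)}\Bigr)\,d\operatorname{area}(x)\le\operatorname{area}V.$$
By (5.1), the integrand increases to $\infty$ everywhere. $\blacksquare$

**Proposition 5.4 (Persistent Points Are Negligible).** *If the combinatorics is not periodic, then the set of persistent nonescaping points has zero area.*

*Proof.* Take $s$ from Lemma 5.2, and set $m=s+2$ and $V=P_m(c_0)$. Then $f^{m-1}(V)=P_1(v_s)$. Let
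$$\mathcal V=\bigcup_{k\in\mathbb Z}(V+k\pi)=f^{-1}\bigl(P_{m-1}(\lambda)\cup P_{m-1}(-\lambda)\bigr).$$

Suppose that a free point $x\in V$ first returns to $\mathcal V$ at time $r\ge1$, with $x_r\in V+k\pi$. We call $U=P_{m+r}(x)$ a *return domain*, and define $g=f^r-k\pi$ on $U$.

The pieces $f^j(U)$ with $0<j<r$ are disjoint from $\mathcal V$, so they contain no critical points. Hence $g:U\to V$ has degree two if $c_0\in U$, and is conformal otherwise. Different return domains are disjoint, and their degrees as pieces are at most twice that of $V$.

Moreover, $f^{m+r-1}(U)=\pm P_1(v_s)$, whose closure avoids $\Gamma$. Since $m+r-1\ge m$, the set $\overline U$ avoids $f^{-m}(\Gamma)$. Thus $\overline U\subset V$.

By Theorem 4.6(c), a persistent orbit visits $\mathcal V$ infinitely often. So it has a point whose translate $x$ by a multiple of $\pi$ lies in $V$ and can be iterated forever by $g$. The $g$-orbit of $x$ consists of points of the form $\pm x_j+k\pi$. By Lemma 4.5, it meets only finitely many return domains. The same is true of the $g$-orbit of $c_0$.

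There are only countably many finite collections of return domains. We may therefore fix one, say $U_0\ni c_0,U_1,\dots,U_l$, that contains the $g$-orbit of $c_0$. It suffices to show that the set $Z$ of nonescaping points whose $g$-orbits stay in these domains has zero area.

Let $r_i$ be the return time of $U_i$. Choose $A$ such that $\{|\operatorname{Re}z|\le A\}$ contains $f^j(U_i)$ for all $i$ and all $j<m+r_i$, and truncate. Then $g$ maps $U_i^*$ onto $V^*$ with unchanged degree. By (Q2) and $\overline{U_i}\subset V$, we have $U_i^*\Subset V^*$. By (Q1), the $g$-orbits of $c_0$ and of all points of $Z$ stay in $\bigcup U_i^*$.

Finally, if $g^p(c_0)\in W_n(c_0)$ for all $n$, then applying $f$ shows that the combinatorics is periodic. So Proposition 5.3 applies, and $Z$ has zero area. $\blacksquare$

*Proof of Theorem 1.3.* Combine Lemma 4.3, Theorem 4.6 and Propositions 5.1 and 5.4. $\blacksquare$

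## 6. Further Results

### Squeezing in the parameter plane

We now regard $v_n(\lambda)$ as an entire function of $\lambda$. The *bifurcation locus* $\mathcal B\subset\mathbb C$ is the set where the family $(v_n)$ is not normal. The *stable components* are the components of $\mathbb C\setminus\mathcal B$. As in [RS, Section 4], we prescribe the critical orbit one step at a time.

**Lemma 6.1 (Curves Near Infinity).** *There is $R>0$ such that every curve in $\{|\lambda|\ge R\}$ of diameter at least $10$ contains a parameter $\lambda$ with $v_n'(\lambda)\to\infty$.*

*Proof.* In this proof, constants are absolute. Call a curve *good* if it starts at a point $a$ at distance at least $1$ from all critical points, stays in $\overline{\mathbb D_{1/2}(a)}$, and ends on the boundary of this disk. Up to orientation, every curve of diameter at least $10$ has a good subcurve.

We construct nested subcurves $\gamma_j$ of the given curve such that $v_j(\gamma_j)$ is good. Since $v_0$ is the identity, $\gamma_0$ exists and has diameter at most $1$. Let $\lambda,\lambda'$ be the endpoints of $\gamma_j$, with images $a,a'$ under $v_j$. From $\sin a-\sin a'=2\cos\frac{a+a'}2\sin\frac{a-a'}2$ we obtain
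$$|\lambda\sin a-\lambda'\sin a'|\ge|\lambda|\,|\sin a-\sin a'|-|\sin a'|\ge(cR-C)e^{|\operatorname{Im}a|}.$$
For large $R$, the curve $v_{j+1}(\gamma_j)$ thus has diameter at least $10$, and $\gamma_{j+1}$ exists.

At a parameter in $\bigcap\gamma_j$, the critical orbit keeps distance at least $1/2$ from the critical points. Hence $|\cos v_j|\ge c\max(1,|\sin v_j|)$ for all $j$. Since $v_0'=1$ and
$$v_{j+1}'=\sin v_j+\lambda\cos(v_j)\,v_j',$$
we get $|v_{j+1}'|\ge2|v_j'|$ for all $j$, provided that $R$ is large. $\blacksquare$

*Proof of Corollary 1.5.* Let $W$ be a stable component. By Theorem 1.1, it contains a hyperbolic or an infinitely renormalizable parameter. In either case the critical orbit of this parameter is bounded. By normality, $(v_n)$ is locally bounded on $W$.

The derivatives $v_n'$ are then also locally bounded, so $W$ is bounded by Lemma 6.1. By the maximum principle, $W$ is simply connected. Hence $\mathbb C\setminus W$ is connected.

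If $\mathcal B$ were disconnected, two of its points would be separated by a connected subset of $\mathbb C\setminus\mathcal B$, and hence by a single stable component. We have just seen that this is impossible. $\blacksquare$

### Other families

The symmetry of the sine is essential in Section 4, where it guarantees that the fence separates the two critical values. For a general cosine map $a\cos z+b$, both critical values might lie in the same piece at every depth. Pieces would then have infinite degree, and our argument would not apply. We do not know whether Theorem 1.4 holds for all such maps.
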